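\documentclass[letterpaper,10pt]{article}
\usepackage[textwidth=135mm,textheight=205mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\FC}{\mathscr{C}}
\newcommand{\lc}{\ell_{\mathcal{C}}}
\newcommand{\tG}{\widetilde{\Gamma}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Sharp asymptotics for small translation lengths of pseudo-Anosov maps on the curve complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $(S_\alpha,\psi_\alpha)$ range over the fibers and monodromies in a fibered cone of a hyperbolic $3$-manifold. We show that the reciprocal of the asymptotic translation length of $\psi_\alpha$ on the curve complex equals an explicit lattice covering radius, up to an error $O(|\chi(S_\alpha)|)$ which is uniform on the whole cone. This gives the exact leading term in a theorem of Kin--Shin and proves a conjecture of Baik--Shin--Wu. Conversely, we show that every pseudo-Anosov map with translation length $O(1/\chi^2)$ and $|\chi|$ large is governed by a $2$-dimensional slice of a fibered cone, once boundedly many points are removed. It follows that all pseudo-Anosov maps have translation length at least $(4-o(1))/\chi^2$, and that the minimal translation length on the closed surface of genus $g$ is $1/(g^2+O(g))$.
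\end{abstract}

\section{Introduction}

Throughout, $S=S_{g,n}$ is a connected orientable surface with genus $g$ and $n$ punctures, $S_g=S_{g,0}$, and $\Mod(S)$ is the mapping class group. Whenever we speak of the curve complex $\C(S)$, we assume that $S$ is non-sporadic, i.e., $3g-3+n\ge2$. Its $1$-skeleton has a vertex for each isotopy class of essential simple closed curves and an edge of length $1$ for each disjoint pair. The \textit{asymptotic translation length} of $f\in\Mod(S)$ is
$$\lc(f)=\lim_{j\to\infty}\frac{d_\C(\gamma,f^j(\gamma))}{j},$$
where $\gamma$ is any vertex. It is positive when $f$ is pseudo-Anosov \cite{MM99}. For $H<\Mod(S)$, let $L_\C(H)$ be the least value of $\lc$ on the pseudo-Anosov elements of $H$. We write $A\asymp B$ if $A/B$ lies between two positive constants.

Gadre and Tsai \cite{GT11} proved that $\lc(f)\ge c/\chi(S)^2$ for a universal $c>0$ and all pseudo-Anosov $f$. Kin and Shin showed that fibered $3$-manifolds realize this order. Suppose that a pseudo-Anosov map $\psi$ of $S$ fixes a primitive class $\xi_0\in H^1(S;\Z)$. Let $\widetilde S$ be the associated $\Z$-cover, $h$ the generator of its deck group, and $\widetilde\psi$ a lift of $\psi$. Their main theorem \cite[Theorem 1]{KS19} says that for large $n$, the monodromy $\psi_n$ of the fiber $R_n=\widetilde S/\langle h^n\widetilde\psi\rangle$ of the mapping torus $M_\psi$ satisfies
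\begin{equation}\label{eq:KS}
\lc(\psi_n)\asymp 1/\chi(R_n)^2 .
\end{equation}

This has been extended in several directions. Let $M$ be an orientable finite-volume hyperbolic $3$-manifold, closed or cusped, and let $\FC\subset H^1(M;\R)$ be an open fibered cone. A primitive integral class $\alpha\in\FC$ has a fiber $S_\alpha$ and a monodromy $\psi_\alpha$, and its Thurston norm is $\|\alpha\|=|\chi(S_\alpha)|$. Let $V\subset H^1(M;\R)$ be a rational subspace of dimension $d+1\ge2$ which meets $\FC$. Baik, Shin and Wu \cite{BSW21} proved that $\lc(\psi_\alpha)=O(\|\alpha\|^{-1-1/d})$ for classes in $V$ which stay projectively away from $\partial\FC$. They conjectured that the exponent is sharp for every $d$. Baik, Kin, Shin and Wu \cite{BKSW23} verified this for $d=2$ with the magic manifold, and proved that
\begin{equation}\label{eq:BKSW}
\lc(\psi_\alpha)=O(1/\|\alpha\|)\quad\text{on all of }\FC .
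\end{equation}
The work closest to ours is that of Strenner \cite{Str23}. For the \textit{arc} complex, and assuming that all singularities are at punctures, he used Frobenius numbers and lattice geometry to find the accumulation points of the translation length multiplied by $\|\alpha\|^{1+1/d}$. He raised the problems of removing that assumption and of treating the curve complex.

Our first theorem estimates $\lc(\psi_\alpha)$ from both sides for every class in the cone. Let $G\subset V^*$ be the lattice dual to $V\cap H^1(M;\Z)$, and put
$$\D=\{x\in V^*:\alpha(x)\ge0\text{ for all }\alpha\in\FC\cap V\}.$$
A primitive class $\alpha\in\FC\cap V$ determines a polytope $P_\alpha=\D\cap\alpha^{-1}(1)$ and a lattice $\Lambda_\alpha=G\cap\ker\alpha$, both of dimension $d$. Their \textit{covering radius} is
$$\rho(\alpha)=\inf\{t>0: tP_\alpha+\Lambda_\alpha=\alpha^{-1}(t)\}.$$

\begin{theorem}\label{thm:main}
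There is a constant $C=C(\FC,V)$ such that every primitive class $\alpha\in\FC\cap V$ with non-sporadic fiber satisfies
$$\left|\frac1{\lc(\psi_\alpha)}-\rho(\alpha)\right|\le C\,|\chi(S_\alpha)|.$$
Moreover, $\lc(\psi_\alpha)\asymp1/\rho(\alpha)$ for these classes.
\end{theorem}

One may take $V=H^1(M;\R)$, and $\alpha$ may approach $\partial\FC$.

Suppose that a pseudo-Anosov map $f$ of $S$ fixes a primitive class $\xi\in H^1(S;\Z)$. Let $\alpha\in H^1(M_f;\Z)$ be the class of the fibration, and let $\beta\in H^1(M_f;\Z)$ be an extension of $\xi$. The \textit{rotation width} $w(f,\xi)$ is the length of the smallest closed interval which contains $\beta(o)/\alpha(o)$ for all closed orbits $o$ of the suspension flow. It is positive and does not depend on $\beta$. Theorem~\ref{thm:main} turns \eqref{eq:KS} into an asymptotic formula.

\begin{corollary}\label{cor:KS}
The sequence $(R_n,\psi_n)$ of Kin and Shin satisfies
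$$\frac1{\lc(\psi_n)}=\frac{n^2}{w(\psi,\xi_0)}+O(n),\qquad \lim_{n\to\infty}\chi(R_n)^2\,\lc(\psi_n)=\chi(S)^2\,w(\psi,\xi_0).$$
\end{corollary}

It also proves \cite[Conjecture 1]{BSW21}, in every slice of every fibered cone and with the best constant. For a convex body $P\subset\R^d$, let $\vartheta(P)$ be the infimum of $\vol(P)/\vol(\R^d/\Lambda)$ over the lattices $\Lambda$ with $P+\Lambda=\R^d$.

\begin{corollary}\label{cor:BSW}
Fix a primitive class $\alpha_0\in\FC\cap V$. Consider sequences of primitive classes $\alpha\in\FC\cap V$ with $\|\alpha\|\to\infty$ which converge projectively to $\alpha_0$.
\begin{enumerate}
\item[(1)] For every real $r\in[1+\frac1d,2]$, some such sequence has $\lc(\psi_\alpha)\asymp|\chi(S_\alpha)|^{-r}$.
\item[(2)] The largest limit of $(\|\alpha\|/\|\alpha_0\|)^{1+1/d}\,\lc(\psi_\alpha)$ along such a sequence is
$$\bigl(\vol(P_{\alpha_0})/\vartheta(P_{\alpha_0})\bigr)^{1/d},$$
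where volume is normalized so that $\Lambda_{\alpha_0}$ has covolume $1$.
\end{enumerate}
\end{corollary}

Next we prove a converse. An invariant cohomology class, which is the input of the Kin--Shin construction, is the only source of translation lengths of order $1/\chi^2$.

\begin{theorem}\label{thm:converse}
For each $\epsilon>0$ there is a constant $C$ with the following property. Let $f$ be a pseudo-Anosov map of a surface $S$ with $|\chi(S)|\ge C$ and $1/\lc(f)\ge\epsilon\,\chi(S)^2$. Then there are an $f$-invariant set $Z$ of at most $C$ singular points, and a primitive class $\xi\in H^1(S\setminus Z;\Z)$ fixed by $f'=f|_{S\setminus Z}$, such that
$$\left|\frac1{\lc(f)}-\frac1{w(f',\xi)}\right|\le C\,|\chi(S)|.$$
\end{theorem}

Finally, Kin and Shin proved that $L_\C(\Mod(S_g))\le1/(g^2-2g-1)$ for $g\ge3$. This differs from the lower bound of Gadre and Tsai by a large constant factor. Theorem~\ref{thm:converse} lets us close the gap. Let $\mathcal H(S_g)$ be the hyperelliptic mapping class group and $D_n$ the disk with $n$ punctures.

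\begin{theorem}\label{thm:sharp}
There is a universal constant $C$ such that every pseudo-Anosov map $f$ of every non-sporadic surface $S$ satisfies
$$\lc(f)\ge\frac{4}{\chi(S)^2+C|\chi(S)|}.$$
The constant $4$ is optimal. More precisely,
\begin{enumerate}
\item[(1)] $1/L_\C(H)=g^2+O(g)$ for $H=\Mod(S_g)$ and $\mathcal H(S_g)$, and
\item[(2)] $1/L_\C(H)=n^2/4+O(n)$ for $H=\Mod(S_{0,n})$, $\Mod(D_n)$ and $\Mod(S_{1,n})$.
\end{enumerate}
\end{theorem}

In particular, $g^2L_\C(\Mod(S_g))\to1$. We do not determine the linear terms in these estimates.

The proofs use several earlier ideas. Our upper bounds for $\lc$ follow a fixed curve in an abelian cover, as in \cite{KS19,BSW21}. The comparison of crossing data with translates of $\D$ follows \cite{Str23}. The passage from saddle connections to rectangles comes from Minsky and Taylor \cite{MT17}. Margalit, Strenner, Taylor and Yurtta\c{s} \cite[Section 3]{MSTY24} also bound $\lc$ from below by comparing non-crossing saddle connections.

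\section{Proof of Theorem \ref{thm:main}}

All our upper bounds for $\lc$ rest on the following consequence of the triangle inequality \cite[Lemma 2.1]{KS19}: for an essential curve $\gamma$ and $k>0$,
\begin{equation}\label{eq:disjoint}
\gamma\cap f^k(\gamma)=\emptyset\quad\Longrightarrow\quad 1/\lc(f)\ge k.
\end{equation}
We first set up the remaining tools for an arbitrary pseudo-Anosov homeomorphism $f$ of $S$, since they are needed again for Theorem~\ref{thm:converse}.

\subsection{Rectangles and triangulations}

Let $\overline S$ be $S$ with its punctures filled in. Let $\Sigma\subset\overline S$ consist of the punctures and the singularities of $f$, and put $S^\circ=\overline S\setminus\Sigma$. We use a flat structure in which $f$ stretches horizontally and contracts vertically by $\lambda>1$. No saddle connection is horizontal or vertical. Let $X$ be the universal cover of $S^\circ$ and $\overline X$ its metric completion. The points of $\overline X\setminus X$ are called \textit{singular}.

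Let $\Pi$ be the group of all lifts to $X$ of powers of $f$, and put $\deg\phi=j$ if $\phi$ lifts $f^j$. This is the fundamental group of the mapping torus of $f|_{S^\circ}$, so it maps onto $\pi_1(M_f)$. We take $\deg$ as the class of the fibration and write $[\phi]$ for the homology class of $\phi$ in $M_f$. Let $\FC$ be the fibered cone containing $\deg$. We need two results of Fried \cite{Fri79,Fri82}. For the cusped case, see \cite[Sections 1, 2 and Appendix A]{Lan19}.

\begin{enumerate}
\item[(F1)] All fibers in $\FC$ are cross sections of the same suspension flow. Thus for primitive $\alpha\in\FC$ we have $S_\alpha^\circ=X/\ker(\alpha:\Pi\to\Z)$, and $\phi\in\Pi$ descends to $\psi_\alpha^{\alpha(\phi)}$. The horizontal and vertical foliations of $X$, without their measures, descend to those of $\psi_\alpha$.
\item[(F2)] The cone dual to $\FC$ in $H_1(M_f;\R)$ is the smallest closed convex cone containing the classes of the closed orbits. Here punctures are blown up to boundary circles.
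\end{enumerate}

A \textit{rectangle} is a subset $R\subset\overline X$, with no singular point in its interior, which the developing map sends homeomorphically onto a product $I(R)\times J(R)$ of compact intervals. Each side contains at most one singular point. Two sets \textit{overlap} if their interiors meet. We write $R\preceq R'$ if $R$ and $R'$ overlap and
$$I(R)\subset I(R'),\qquad J(R)\supset J(R').$$
In this case $R\cap R'$ is the subrectangle over $I(R)\times J(R')$, and it follows that $\preceq$ is transitive. Rectangles and the relation $\preceq$ depend only on the unmeasured foliations. By (F1) they are the same for all $\psi_\alpha$.

An \textit{edge} is a saddle connection $e\subset\overline X$ which is a diagonal of a rectangle. When comparing different fibers, we identify an edge with this rectangle. Let $Q^-(e)$ and $Q^+(e)$ be its maximal vertical and maximal horizontal extensions. Each has a singular point in the interior of every side. Let $t^-(e)<t^+(e)$ be their ratios of width to height.

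We use Gu\'eritaud's construction \cite[Section 2]{Gue16} of Agol's veering triangulation \cite{Ago11}. For $t$ outside a closed discrete subset of $(0,\infty)$, the edges with $t^-(e)<t<t^+(e)$ form a triangulation $T(t)$ of $\overline X$. This is the Delaunay triangulation for rectangles of ratio $t$, and it lifts a triangulation of $\overline S$ with vertex set $\Sigma$. As $t$ increases through an exceptional value, each edge $e$ with $t^+(e)=t$ is \textit{flipped}. That is, it is replaced by the other diagonal of the quadrilateral spanned by the singular points of $Q^+(e)$. The new edge $e'$ has $Q^-(e')=Q^+(e)$.

Rescale the horizontal direction so that $t=1$ is not exceptional, and put $T_j=T(\lambda^{2j})$. Then $\phi T_j=T_{j+\deg\phi}$. In $\overline S$, each $T_j$ has $N=2|\chi(S^\circ)|$ triangles and $3N/2$ edges. By the Euler--Poincar\'e formula, $f$ has at most $4g-4+n$ singularities other than punctures, so
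\begin{equation}\label{eq:N}
2|\chi(S)|\le N\le6|\chi(S)|.
\end{equation}
Let $j(e)$ be the largest integer $j$ with $\lambda^{2j}<t^-(e)$. Then
\begin{equation}\label{eq:life}
t^+(e)<\lambda^{2(j(e)+2N)}.
\end{equation}
Indeed, otherwise $e$ would belong to $2N$ of the triangulations $T_j$, and $T_0$ would have edges of $2N$ different slopes.

For a triangle $\Delta$ of $T(t)$, let $R(\Delta)$ be the smallest rectangle containing $\Delta$.

\begin{lem}\label{lem:monotone}
\begin{enumerate}
\item[(1)] If $t\le t'$ and triangles $\Delta\in T(t)$, $\Delta'\in T(t')$ overlap, then $R(\Delta)\preceq R(\Delta')$.
\item[(2)] For each edge $e$ there are triangles $\Delta^-\in T_{j(e)}$ and $\Delta^+\in T_{j(e)+2N}$ with $R(\Delta^-)\preceq Q^-(e)$ and $Q^+(e)\preceq R(\Delta^+)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a flip in a rectangle $Q$. Each old triangle $\Delta$ has the full height of $Q$, and each new triangle $\Delta'$ has its full width. Hence $R(\Delta)\preceq Q\preceq R(\Delta')$. For (1), take a common point which lies on no edge, and follow the triangle containing it through the flips. For (2), follow such a point backwards from the flip which creates $e$, and forwards from the flip which removes $e$, using \eqref{eq:life}.
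\end{proof}

\begin{lem}\label{lem:lower}
Let $k>0$, and let $\kappa$ be an integer-valued function on the edges with $\kappa(\phi e)=\kappa(e)+\deg\phi$. Suppose that whenever $\kappa(e')-\kappa(e)>k$, there is $\phi\in\Pi$ of degree $0$ with $Q^+(e)\preceq Q^-(\phi e')$. Then $1/\lc(f)\le k$.
\end{lem}

\begin{proof}
Let $\sigma\subset\overline X$ be an oriented saddle connection starting at $p$. Grow a rectangle whose diagonal is an initial segment of $\sigma$, until a second singular point $p'$ appears on its boundary. Call the result $R_\sigma$. The point $p'$ is on one of the two sides not containing $p$. So the segment $e_\sigma=pp'$ is an edge whose rectangle has the full height or the full width of $R_\sigma$. In either case,
$$Q^-(e_\sigma)\preceq R_\sigma\preceq Q^+(e_\sigma).$$
Any singular point on the diagonal $\sigma\cap R_\sigma$ is $p$ or $p'$. Its horizontal coordinate therefore lies in the interior of $I(Q^+(e_\sigma))$.

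Suppose that $Q^+(e_\sigma)\preceq Q^-(e_{\sigma'})$. Then $R_\sigma\preceq Q^+(e_\sigma)\preceq R_{\sigma'}$. The segment $\sigma$ crosses $R_\sigma\cap R_{\sigma'}$ from bottom to top, and $\sigma'$ crosses it from left to right, so they meet there. A singular meeting point would be a corner of $R_{\sigma'}$, which the previous paragraph excludes. Also $I(R_\sigma)\ne I(R_{\sigma'})$, so the slopes differ. Thus $\sigma$ and $\sigma'$ cross transversely at a point of $X$.

Every essential curve $\gamma$ in $S$ has a flat geodesic representative in $\overline S$ made of saddle connections. It is standard that the representatives of disjoint curves never cross transversely in $S^\circ$ (see \cite{MT17} or \cite[Section 3]{MSTY24}). Choose an oriented lift $\sigma$ of one saddle connection of $\gamma$, and put $\kappa(\gamma)=\kappa(e_\sigma)$. By the hypothesis and the last paragraph, $|\kappa(\gamma)-\kappa(\gamma')|\le k$ whenever $\gamma$ and $\gamma'$ are disjoint, whatever choices are made. We can make the choices so that $\kappa(f^j(\gamma))=\kappa(\gamma)+j$. Hence $d_\C(\gamma,f^j(\gamma))\ge j/k$.
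\end{proof}

\subsection{A directed graph}

Let $\tG$ be the directed graph whose vertices are the pairs $(\Delta,j)$, where $\Delta$ is a triangle of $T_j$. We call $j$ the \textit{level}. There is an arrow $(\Delta,j)\to(\Delta',j+1)$ when $\Delta$ and $\Delta'$ overlap. The group $\Pi$ acts freely by $\phi(\Delta,j)=(\phi\Delta,j+\deg\phi)$. The quotient $\Gamma=\tG/\Pi$ is finite, and its $N$ vertices are the triangles of $T_0$ in $\overline S$.

\textit{Walks} always follow the arrows, and a \textit{cycle} is a closed walk with no repeated vertex. A cycle of $\Gamma$ lifts to a walk from some $v$ to $\phi v$. We call $\phi$ its \textit{element}, which is defined up to conjugacy, and $[\phi]$ its \textit{class}. A directed graph is \textit{primitive} if there is $E$ such that, for all $k\ge E$, every ordered pair of vertices is joined by a walk of length $k$. The least such $E$ is its \textit{exponent}.

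\begin{lem}\label{lem:graph}
\begin{enumerate}
\item[(1)] If $i\le j$ and $\Delta\in T_i$, $\Delta'\in T_j$ overlap, then there is a walk from $(\Delta,i)$ to $(\Delta',j)$. Whenever there is such a walk, $R(\Delta)\preceq R(\Delta')$.
\item[(2)] If $\Delta,\Delta'\in T_j$ share an edge, then there are walks of length $2N$ from $(\Delta,j)$ and $(\Delta',j)$ to a common vertex. In particular, $\tG$ is connected.
\item[(3)] The graph $\Gamma$ is primitive.
\item[(4)] The classes of the cycles of $\Gamma$ generate the group $H_1(M_f;\Z)$, and they span the cone dual to $\FC$.
\end{enumerate}
\end{lem}

Descriptions of the dual cone similar to (4) appear in \cite{Lan19,Str23}.

\begin{proof}
For (1), follow a generic common point through the levels, and use Lemma~\ref{lem:monotone}(1). For (2), the shared edge is not in $T_{j+2N}$ by \eqref{eq:life}. So it passes through the interior of a triangle of $T_{j+2N}$, and this triangle overlaps both $\Delta$ and $\Delta'$. Part (3) follows from (1) because $f$ is topologically mixing.

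Since $\tG$ is connected, $\pi_1(\Gamma)\to\Pi$ is onto. The first homology of a strongly connected directed graph is generated by its cycles. This proves the first claim of (4).

If $\phi$ is the element of a cycle, then $R\preceq\phi R$ for some rectangle $R$. For primitive $\alpha\in\FC$, measure widths in the flat structure of $\psi_\alpha$. Then $\phi$ multiplies widths by $\lambda(\psi_\alpha)^{\alpha(\phi)}$, so $\alpha(\phi)\ge0$. Hence $[\phi]$ is in the dual cone.

Conversely, a positive multiple of any closed orbit is represented by some $\phi$ of positive degree which fixes a point of $\overline X$ and preserves the germ of a horizontal ray from it. No edge is horizontal, so this germ enters the interior of a unique triangle $\Delta_j\in T_j$. The vertices $(\Delta_j,j)$ form a walk from $(\Delta_0,0)$ to $\phi(\Delta_0,0)$. So $[\phi]$ is a sum of classes of cycles. Now (F2) finishes the proof, since there are finitely many cycles.
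\end{proof}

We also use a standard fact about semigroups.

\begin{lem}\label{lem:semigroup}
Suppose that $c_1,\dots,c_k$ generate a lattice $G$ and span a cone $\mathcal K$. There is an integer $m\ge0$ such that every element of $m\sum_i c_i+(G\cap\mathcal K)$ is a nonnegative integral combination of the $c_i$.
\end{lem}

\begin{proof}
An element of $G\cap\mathcal K$ is a nonnegative integral combination plus an element of the finite set $G\cap\sum_i[0,1]c_i$. Write each element of this set as an integral combination, and choose $m$ so that all the coefficients are at least $-m$.
\end{proof}

\subsection{The estimate on the fibered cone}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the constructions above to one fixed monodromy $f$ in $\FC$. We now write $[\phi]$ for the image of $\phi$ in $G$. By Lemma~\ref{lem:graph}(4), the classes of the cycles generate $G$ and span $\D$. The cone $\D$ has nonempty interior, because $\overline\FC$ contains no line. No constant below depends on $\alpha$. Note that $\alpha(x)=O(\|\alpha\|)$ for $x$ in a bounded subset of $V^*$.

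There are three steps. The first describes the classes of walks, and the other two deduce the two inequalities.

\medskip
\textbf{Step 1.} (\textit{Walks fill the cone $\D$})
For vertices $v,v'$ of $\tG$, put
$$W(v,v')=\{[\phi]:\text{there is a walk from $v$ to $\phi v'$}\}\subset G.$$
We claim that there are $x,y\in V^*$ with
\begin{equation}\label{eq:sandwich}
G\cap(x+\D)\ \subset\ W(v,v')\ \subset\ y+\D .
\end{equation}
A walk in $\Gamma$ decomposes into cycles and a walk of length less than $N$. So $W(v,v')$ lies in finitely many translates of $\D$, hence in a single one. For the other inclusion, fix a walk between the images of $v$ and $v'$ which visits every vertex of $\Gamma$. Any cycles can be inserted into it, and Lemma~\ref{lem:semigroup} applies. Since $\D$ has nonempty interior, the same $x$ and $y$ can be used for any finite set of pairs $(v,v')$.

\medskip
\textbf{Step 2.} (\textit{The inequality $1/\lc(\psi_\alpha)\le\rho(\alpha)+O(\|\alpha\|)$})
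There are finitely many $\Pi$-orbits of edges. Choose representatives $e_1,\dots,e_s$. By Lemma~\ref{lem:monotone}(2), there are vertices $v_i^\pm$ of $\tG$ whose rectangles satisfy $R(v_i^-)\preceq Q^-(e_i)$ and $Q^+(e_i)\preceq R(v_i^+)$. Take $x$ as in \eqref{eq:sandwich} for all the pairs $(v_i^+,v_j^-)$.

Given $\alpha$, put $\kappa(\phi e_i)=\alpha(\phi)$. This is well defined, since an element which fixes a rectangle preserves its width in the flat structure of $\psi_\alpha$. Suppose that
$$l=\kappa(\phi'e_j)-\kappa(\phi e_i)>\rho(\alpha)+|\alpha(x)|.$$
Choose $z\in G$ with $\alpha(z)=l$. Since $\alpha(z-x)>\rho(\alpha)$, the set $z-x+\Lambda_\alpha$ meets $\D$. By \eqref{eq:sandwich}, there is $\phi''\in\Pi$ with $\alpha(\phi'')=l$ and a walk from $v_i^+$ to $\phi''v_j^-$. Lemma~\ref{lem:graph}(1) gives
$$Q^+(\phi e_i)\preceq Q^-(\phi\phi''e_j).$$
The edges $\phi\phi''e_j$ and $\phi'e_j$ differ by an element of $\ker\alpha$. By (F1) we may apply Lemma~\ref{lem:lower} to $\psi_\alpha$, with $\alpha$ in the role of $\deg$. It gives $1/\lc(\psi_\alpha)\le\rho(\alpha)+|\alpha(x)|$.

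\medskip
\textbf{Step 3.} (\textit{The inequality $1/\lc(\psi_\alpha)\ge\rho(\alpha)-O(\|\alpha\|)$})
The commutator subgroup of $\pi_1(M)$ is nonabelian. So there are $\phi_1,\phi_2\in\Pi$ with $[\phi_1]=[\phi_2]=0$ whose images in $\pi_1(M)$ do not commute. Let $K\subset X$ be the union of two polygonal paths, from a point $p$ to $\phi_1p$ and to $\phi_2p$. Let $K_\alpha$ be its image in $S_\alpha$.

Every neighborhood of $K_\alpha$ contains an essential curve of $S_\alpha$. Indeed, a regular neighborhood $Y$ of $K_\alpha$ is connected, and $\pi_1(Y)$ has nonabelian image in $\pi_1(S_\alpha)$. If no component of $\partial Y$ is essential, then $S_\alpha\setminus Y$ consists of disks and once-punctured disks, and every curve can be isotoped into $Y$.

Finitely many triangles of $T_0$ meet $K$, and they cover a neighborhood of $K$. Take $y$ as in \eqref{eq:sandwich} for all pairs of them. If $K\cap\phi K\ne\emptyset$, then $\Delta$ overlaps $\phi\Delta'$ for two such triangles. By Lemma~\ref{lem:graph}(1), according to the sign of $\deg\phi$,
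\begin{equation}\label{eq:meet}
[\phi]\in y+\D\qquad\text{or}\qquad-[\phi]\in y+\D .
\end{equation}

We may assume that $\rho(\alpha)>1$. Choose $z\in V^*$ with $\alpha(z)=\rho(\alpha)-1$ such that $z+\Lambda_\alpha$ misses $\D$. The set $z+y-\D$ contains a point $z'\in G$ at bounded distance from $z$. Then $z'+\Lambda_\alpha$ misses $y+\D$, and the integer $k=\alpha(z')$ equals $\rho(\alpha)+O(\|\alpha\|)$.

If $k\le|\alpha(y)|$, then $\rho(\alpha)=O(\|\alpha\|)$ and there is nothing to prove. Otherwise, no $\phi$ with $\alpha(\phi)=k$ satisfies either alternative in \eqref{eq:meet}. So the compact sets $K_\alpha$ and $\psi_\alpha^k(K_\alpha)$ are disjoint, and \eqref{eq:disjoint} gives $1/\lc(\psi_\alpha)\ge k$.

\medskip
It remains to show that $\lc(\psi_\alpha)\asymp1/\rho(\alpha)$. By the estimate just proved and \eqref{eq:BKSW}, which is \cite[Theorem 3.1]{BKSW23}, it suffices to check that $\|\alpha\|=O(\rho(\alpha))$. Let $\zeta_1,\dots,\zeta_r$ be nonzero integral classes spanning the cone $\overline\FC\cap V$. Choose $x_0\in V^*$ with $\zeta_i(x_0)\notin\Z$ for all $i$. On $\D\cap(x_0+G)$, each $\zeta_i$ is bounded below by a positive constant. Hence $\alpha\ge c\|\alpha\|$ on this set for some constant $c>0$. The set contains a point where $\alpha\le\rho(\alpha)+1$. So $\rho(\alpha)\ge c\|\alpha\|/2$ for all but finitely many $\alpha$.
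\end{proof}

\section{Proofs of Corollaries \ref{cor:KS} and \ref{cor:BSW}}

Suppose that $d=1$ and that $\D$ is spanned by $v_1,v_2$. Then $P_\alpha$ is the segment from $v_1/\alpha(v_1)$ to $v_2/\alpha(v_2)$, and $1/\rho(\alpha)$ is its length in units of a generator of $\Lambda_\alpha$. Taking determinants in a basis of $G$, we get
\begin{equation}\label{eq:plane}
\rho(\alpha)=\frac{\alpha(v_1)\,\alpha(v_2)}{|\det(v_1,v_2)|}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:KS}]
Let $\alpha_0$ be the class of $S$, and let $\beta$ be the extension of $\xi_0$ with $\beta(h)=1$ and $\beta(\widetilde\psi)=0$. The class of $R_n$ is $\alpha_n=n\alpha_0-\beta$. Let $V$ be the span of $\alpha_0$ and $\beta$, and let $v_1,v_2$ be the endpoints of $P_{\alpha_0}$. By (F2), $|\det(v_1,v_2)|=|\beta(v_1)-\beta(v_2)|=w(\psi,\xi_0)$. Also $\alpha_n(v_i)=n+O(1)$ and $\|\alpha_n\|=n|\chi(S)|+O(1)$. Now apply Theorem~\ref{thm:main} and \eqref{eq:plane}.
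\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BSW}]
Choose $z_{d+1}\in G$ with $\alpha_0(z_{d+1})=1$. Let $\pi:V^*\to\ker\alpha_0$ be the projection along $z_{d+1}$, and put $P=\pi(P_{\alpha_0})$. For a lattice $\Lambda\subset\ker\alpha_0$, let $\mu(\Lambda)$ be the least $t$ with $tP+\Lambda=\ker\alpha_0$. This is a continuous function of $\Lambda$.

Along a sequence as in the statement, put $q=\alpha(z_{d+1})$. Then $\alpha/q\to\alpha_0$, so $q\sim\|\alpha\|/\|\alpha_0\|$ and $\pi(qP_\alpha)\to P$. Hence $\rho(\alpha)\sim q\,\mu(\pi\Lambda_\alpha)$. The lattice $\pi\Lambda_\alpha$ has index $q$ in $\Lambda_{\alpha_0}$, so
\begin{equation}\label{eq:density}
\mu(\pi\Lambda_\alpha)^d\,\vol(P)\ge\vartheta(P)\,q .
\end{equation}
In particular, the error term in Theorem~\ref{thm:main} is negligible, and
\begin{equation}\label{eq:mu}
1/\lc(\psi_\alpha)\sim q\,\mu(\pi\Lambda_\alpha).
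\end{equation}
This gives the upper bound in (2).

Given a basis $z_1,\dots,z_d$ of $\Lambda_{\alpha_0}$ and positive integers $k_1,\dots,k_d$, define a primitive class $\alpha$ by $\alpha(z_1)=1$ and $\alpha(z_{i+1})=k_i\alpha(z_i)$. Then $q=k_1\cdots k_d$, and $\alpha/q\to\alpha_0$ as $k_d\to\infty$. The lattice $\pi\Lambda_\alpha$ has the basis
$$k_1z_1-z_2,\quad\dots,\quad k_{d-1}z_{d-1}-z_d,\quad k_dz_d.$$

For (1), take $k_d=n$ and $k_i=\lfloor n^s\rfloor$ for $i<d$, where $s\in[0,1]$. The basis vectors have length $O(n)$. The first $d-1$ of them span a parallelepiped of volume $O(q/n)$, so the lattice hyperplanes parallel to it are at least a constant times $n$ apart. Thus $\mu(\pi\Lambda_\alpha)\asymp n$. By \eqref{eq:mu} we obtain the exponent $r=1+1/(1+s(d-1))$, which takes all the required values.

For (2), let $\Lambda$ be a finite-index subgroup of $\Lambda_{\alpha_0}$. Choose the basis so that $\Lambda=\bigoplus_i m_i\Z z_i$ with $m_i>0$, and take $k_i=nm_i$. Then $\pi\Lambda_\alpha/n\to\Lambda$. Up to scaling, such $\Lambda$ are dense among all lattices. A diagonal sequence therefore makes \eqref{eq:density} an asymptotic equality.
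\end{proof}

\section{Backgrounds for Theorems \ref{thm:converse} and \ref{thm:sharp}}

\subsection{Directed graphs with large exponent}

For integers $1<a_1<\dots<a_k$ with greatest common divisor $1$, the \textit{Frobenius number} $F$ is the largest integer which is not a nonnegative integral combination of them. We use the bound $F\le2a_k^2/k$, which follows from the theorem of Erd\H{o}s and Graham \cite{EG72}.

The next lemma says that the cycle lengths of a graph with quadratic exponent come from a lattice of rank two. Its proof combines the classical comparison of exponents with Frobenius numbers \cite{DM64} and an estimate by successive minima as in \cite{FR07}.

\begin{lem}\label{lem:ranktwo}
Fix $\delta>0$. Let $\Gamma$ be a primitive directed graph with $N$ vertices and exponent $E\ge\delta N^2$, and let $A$ be the set of lengths of its cycles. If $N$ is large enough, there are integers $b(a)$, $a\in A$, such that the vectors $(a,b(a))$ generate $\Z^2$ and
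$$E\le\frac1w+O(N),\qquad\text{where}\quad w=\max_{a\in A}\frac{b(a)}a-\min_{a\in A}\frac{b(a)}a .$$
Moreover, $N^{-2}\le w=O(N^{-2})$. All constants depend only on $\delta$.
\end{lem}

\begin{proof}
Write $A=\{a_1<\dots<a_k\}$. Then $a_k\le N$ and $\gcd A=1$. The graph whose arrows are the walks of length $a_1$ is strongly connected, and it has a loop at each vertex of a shortest cycle. So from such a vertex, every vertex of $\Gamma$ can be reached in exactly $a_1N$ steps. Hence $E\le N+a_1N$, and $a_1\ge\delta N-1$. In particular $k\ge2$.

A maximal family of vertex-disjoint cycles thus has $O(1)$ members. Any two vertices are joined by a walk of length $O(N)$ which runs around every member. This walk meets every cycle of $\Gamma$, so any cycles can be inserted into it. Therefore the Frobenius number of $A$ satisfies
\begin{equation}\label{eq:EF}
E\le F+O(N).
\end{equation}
So $F\ge\delta N^2/2$, and the Erd\H{o}s--Graham bound gives $k\le4/\delta$.

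Define $\alpha:\R^k\to\R$ by $\alpha(x)=\sum_i a_ix_i$. The lattice $\Z^k\cap\ker\alpha$ has covolume $(\sum_i a_i^2)^{1/2}=O(N)$. Let $1\le\mu_1\le\dots\le\mu_{k-1}$ be its Euclidean successive minima. For $j\in\Z$, every point of $\alpha^{-1}(j)$ is within $k\mu_{k-1}$ of an integer point of $\alpha^{-1}(j)$. Applying this to the point whose coordinates all equal $j/\sum_i a_i$, we get
$$F\le k^2N\mu_{k-1}.$$
So $\mu_{k-1}$ is at least a positive constant times $N$. By Minkowski's second theorem $\mu_1\cdots\mu_{k-1}=O(N)$, and hence $\mu_1,\dots,\mu_{k-2}$ are bounded.

Thus $\ker\alpha$ contains a rational subspace $W$ of dimension $k-2$ from a finite list which depends only on $\delta$. Let $c_1,\dots,c_k$ be the images of the standard basis vectors in $G'=\Z^k/(W\cap\Z^k)\cong\Z^2$. Since the list is finite, the integer $m$ of Lemma~\ref{lem:semigroup} for these vectors is $O(1)$. The map $\alpha$ descends to a surjection $G'\to\Z$. Complete it to an isomorphism $G'\to\Z^2$, and write $(a_i,b(a_i))$ for the image of $c_i$. These vectors generate $\Z^2$, so $w>0$, and hence $w\ge N^{-2}$.

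The cone spanned by the $c_i$ meets the line $\alpha=j$ in a segment of length $jw$. For an integer $j\ge1/w$ this segment contains a lattice point. By Lemma~\ref{lem:semigroup}, $j+m\sum_i a_i$ is then a nonnegative integral combination of the $a_i$. So $F\le1/w+O(N)$, and \eqref{eq:EF} gives the bound on $E$. Finally $w=O(N^{-2})$, because $E\ge\delta N^2$.
\end{proof}

\subsection{Rotation width and the Thurston norm}

On a hyperbolic $3$-manifold the Thurston norm is a genuine norm. It takes integer values on integral classes, and it is linear on each closed fibered cone \cite{Thu86}. These facts account for the constant $4$ in Theorem~\ref{thm:sharp}.

\begin{lem}\label{lem:width}
If a pseudo-Anosov map $f$ of $S$ fixes a primitive class $\xi\in H^1(S;\Z)$, then $w(f,\xi)\ge4/\chi(S)^2$.
\end{lem}

\begin{proof}
Let $\alpha$ be the class of the fibration and $\beta$ an integral extension of $\xi$. They form a basis for the integral classes in their span $V$. Write $\beta(P_\alpha)=[r_-,r_+]$, so that $w=w(f,\xi)=r_+-r_-$ by (F2). The cone $\overline\FC\cap V$ is spanned by $\zeta_1=\beta-r_-\alpha$ and $\zeta_2=r_+\alpha-\beta$. We have $|\det(\zeta_1,\zeta_2)|=w$ and $\|\zeta_1\|+\|\zeta_2\|=w\|\alpha\|$. So the unit vectors $\omega_i=\zeta_i/\|\zeta_i\|$ satisfy
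$$|\det(\omega_1,\omega_2)|=\frac{w}{\|\zeta_1\|\,\|\zeta_2\|}\ge\frac4{w\,\chi(S)^2}.$$
It suffices to show that $|\det(\omega_1,\omega_2)|\le1$.

The lattice points of an open cone generate the lattice. So on $\overline\FC\cap V$ the norm agrees with an integral linear form. In suitable integral coordinates this form is $(x,y)\mapsto my$, where $m$ is a positive integer. Then $\omega_1$ and $\omega_2$ lie on the line $y=1/m$, at some distance $l$ from each other, and $|\det(\omega_1,\omega_2)|=l/m$. Moreover,
$$l\le l\,\|(1,0)\|=\|\omega_1-\omega_2\|\le2.$$

Suppose that $l/m>1$. Then $m=1$ and $l>1$, so the open segment from $\omega_1$ to $\omega_2$ contains a lattice point. This is a class in $\FC$ of norm $1$. Its fiber has Euler characteristic $-1$ and carries a pseudo-Anosov map, so it is a once-punctured torus. But a hyperbolic once-punctured torus bundle has first Betti number $1$, whereas $\dim V=2$.
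\end{proof}

\section{Proof of Theorem \ref{thm:converse}}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
We use the notation of Sections 2.1 and 2.2 for $f$. By \eqref{eq:N}, $N\asymp|\chi(S)|$. All constants depend only on $\epsilon$, and $N$ is assumed to be large.

In Step 1 we apply Lemma~\ref{lem:ranktwo} to $\Gamma$. In Steps 2 and 3 we show that the resulting integers $b(a)$ are the periods of a cohomology class. In Step 4 we find a curve which is disjoint from a distant iterate.

\medskip
\textbf{Step 1.} (\textit{The exponent is large})
Let $E$ be the exponent of $\Gamma$, and let $e,e'$ be edges with $j(e')-j(e)>E+2N$. Take $\Delta^+$ for $e$ and $\Delta^-$ for $e'$ as in Lemma~\ref{lem:monotone}(2). Their levels differ by more than $E$. So there is a walk from $(\Delta^+,j(e)+2N)$ to $\phi(\Delta^-,j(e'))$ for some $\phi$ of degree $0$, and then $Q^+(e)\preceq Q^-(\phi e')$. Lemma~\ref{lem:lower}, with $\kappa(e)=j(e)$, gives $1/\lc(f)\le E+2N$.

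Hence $E\ge\epsilon N^2/72$. Let $b(a)$ and $w$ be given by Lemma~\ref{lem:ranktwo}. Then
\begin{equation}\label{eq:half}
1/\lc(f)\le1/w+O(N).
\end{equation}
Put $\theta=\min_{a\in A}b(a)/a$ and $\eta=6Nw$. Since $\eta=O(1/N)$, we may assume that $\eta<1/10$. For every cycle length $a$,
\begin{equation}\label{eq:cycle}
0\le b(a)-a\theta\le aw .
\end{equation}

\medskip
\textbf{Step 2.} (\textit{A homomorphism $\beta:\Pi\to\Z$})
By \eqref{eq:cycle}, if $\Gamma$ has a closed walk of length $j$, then $j\theta$ is within $jw$ of an integer. Fix a base vertex of $\Gamma$. For each vertex $v$, let $l(v)<N$ be the length of a shortest walk from the base vertex to $v$, and put
$$u(v)=l(v)\,\theta\in\R/\Z .$$
Suppose that there is a walk of length $j\le2N$ from $v$ to $v'$. Let $l'<N$ be the length of a walk from $v'$ to the base vertex. There are closed walks of lengths $l(v)+j+l'\le4N$ and $l(v')+l'\le2N$. So $u(v')-j\theta$ is within $\eta$ of $u(v)$.

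For a vertex $v$ of $\tG$ of level $j$, with image $\bar v$ in $\Gamma$, put $\hat u(v)=u(\bar v)-j\theta$. We have just proved (a) below, and (b) follows from it by Lemma~\ref{lem:graph}(2).
\begin{enumerate}
\item[(a)] The values of $\hat u$ at the ends of a walk of length at most $2N$ are within $\eta$ of each other.
\item[(b)] The values of $\hat u$ on two triangles of $T_j$ which share an edge are within $2\eta$ of each other.
\end{enumerate}

The dual graph of $T_j$ in $X$ is a tree. So on each level, $\hat u$ has a real-valued lift $U$ which changes by at most $2\eta$ between adjacent triangles. For overlapping $\Delta\in T_j$ and $\Delta'\in T_{j+1}$, the difference $U(\Delta',j+1)-U(\Delta,j)$ is within $\eta$ of an integer, by (a). Move a point along a generic path in $X$, and follow the pair $(\Delta,\Delta')$ containing it. At each change of the pair, this integer changes by at most $6\eta<1$. So it depends only on $j$. After adding an integer to $U$ on each level, we may assume that $U$ changes by at most $\eta$ along every arrow. By (a) and induction on the length, using $3\eta<1$,
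\begin{equation}\label{eq:short}
|U(v')-U(v)|\le\eta\quad\text{for every walk from $v$ to $v'$ of length at most $2N$.}
\end{equation}

For $\phi\in\Pi$, the function $v\mapsto U(\phi v)-U(v)+\theta\deg\phi$ takes integer values. It changes by at most $2\eta$ along an arrow, and $\tG$ is connected. So it is a constant $\beta(\phi)$:
\begin{equation}\label{eq:beta}
U(\phi v)-U(v)=\beta(\phi)-\theta\deg\phi .
\end{equation}
It follows that $\beta:\Pi\to\Z$ is a homomorphism. If $\phi$ is the element of a cycle of length $a$, then $\deg\phi=a$. By \eqref{eq:cycle}--\eqref{eq:beta}, the integers $\beta(\phi)$ and $b(a)$ are both within $\eta$ of $a\theta$. Therefore
\begin{equation}\label{eq:periods}
(\deg\phi,\beta(\phi))=(a,b(a)).
\end{equation}
In particular $(\deg,\beta):\Pi\to\Z^2$ is onto. So the restriction of $\beta$ to $\ker(\deg)=\pi_1(S^\circ)$ is a primitive $f$-invariant class $\xi\in H^1(S^\circ;\Z)$.

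\medskip
\textbf{Step 3.} (\textit{Filling in almost all singular points})
For $p\in\Sigma$, let $m_p$ be the number of corners of triangles of $T_0$ at $p$ in $\overline S$. Let $\xi_p$ be the value of $\xi$ on a small loop around $p$. This loop is represented by an element of degree $0$ which moves some triangle by $m_p$ steps in the dual tree. So $|\xi_p|\le2\eta m_p$ by \eqref{eq:beta}, and
$$\sum_{p\in\Sigma}|\xi_p|\le6\eta N=36N^2w=O(1).$$
Thus the $f$-invariant set $Z=\{p\in\Sigma\cap S:\xi_p\ne0\}$ has $O(1)$ elements.

Put $f'=f|_{S\setminus Z}$. The kernel of $\Pi\to\pi_1(M_{f'})$ is normally generated by loops around points with $\xi_p=0$. So $\beta$ is a class on $M_{f'}$, and $\xi$ is a primitive invariant class on $S\setminus Z$. The map $f'$ is pseudo-Anosov, and it has the same $X$, $\Pi$ and $\Gamma$ as $f$. By (F2), Lemma~\ref{lem:graph}(4) for $f'$, and \eqref{eq:periods}, we conclude that
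$$w(f',\xi)=w.$$
In view of \eqref{eq:half}, it remains to show that $1/\lc(f)\ge1/w-O(N)$.

\medskip
\textbf{Step 4.} (\textit{A curve on which $u$ is almost constant})
Divide $\R/\Z$ into $m$ equal arcs, rotated uniformly at random. Color each triangle of $T_0$ in $\overline S$ by the arc containing its value of $u$. By (b), a given edge separates two colors with probability at most $2\eta m$. So for some rotation, the number $s$ of such edges is at most $3N\eta m$. Since $N\eta=O(1)$, we can choose $m\asymp N$ so that $s\le|\chi(S)|/4$.

Let $\mathcal N\subset\overline S$ be a thin open regular neighborhood of the union of these $s$ closed edges. Then $\chi(S\cap\mathcal N)\ge-s$, and $\mathcal N$ has at most $2s$ boundary circles. Suppose that no component $Y$ of $S\setminus\mathcal N$ contains an essential curve of $S$. Then each $Y$ is planar with at most one puncture, so $\chi(Y)\ge1-|\pi_0(\partial Y)|$. Adding up gives $\chi(S)\ge-3s$, a contradiction. Hence there is an essential curve $\gamma$ of $S$, contained in $S^\circ$, which meets triangles of only one color.

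Suppose that $\gamma$ meets $f^k(\gamma)$, where $k>0$. By Lemma~\ref{lem:graph}(1), $\Gamma$ has a walk of length $k$ from some $v$ to some $v'$ of the same color. The increment of $U$ along a lift of this walk is congruent to $u(v')-u(v)-k\theta$ modulo $1$. By \eqref{eq:beta}, increments of $U$ along arrows are $\Pi$-invariant. Decompose the walk into cycles and a walk of length less than $N$. Then \eqref{eq:cycle}--\eqref{eq:periods} show that the increment lies in $[-\eta,kw+\eta]$. With $\eta'=\eta+1/m=O(1/N)$, it follows that
\begin{equation}\label{eq:interval}
[\,k\theta-\eta',\ k\theta+kw+\eta'\,]\ \text{ contains an integer.}
\end{equation}

Let $q\le N$ be the denominator of $\theta$ in lowest terms. The number $\theta+w$ also has denominator at most $N$, so $w\ge1/(qN)$, that is, $1/q\le Nw$. Hence any $N$ consecutive integers include a $k$ with $k\theta\in(\eta',\eta'+Nw]+\Z$. Choose such a $k$ among the $N$ largest integers less than
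$$\frac{1-2\eta'-Nw}{w}=\frac1w-O(N).$$
Then $k>0$ and \eqref{eq:interval} fails. So $\gamma$ and $f^k(\gamma)$ are disjoint, and \eqref{eq:disjoint} gives $1/\lc(f)\ge1/w-O(N)$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $C_0$ be the constant of Theorem~\ref{thm:converse} for $\epsilon=1/4$. The finitely many surfaces with $|\chi(S)|<C_0$ are covered by the bound of Gadre and Tsai, once $C$ is large enough. So we may assume that $|\chi(S)|\ge C_0$ and $1/\lc(f)\ge\chi(S)^2/4$. Apply Theorem~\ref{thm:converse} to $f$, and then Lemma~\ref{lem:width} to $f'$ on $S\setminus Z$. We get
$$\frac1{\lc(f)}\le\frac1{w(f',\xi)}+C_0|\chi(S)|\le\frac{(|\chi(S)|+C_0)^2}4+C_0|\chi(S)|.$$
This proves the general inequality, and with it the upper bounds for $1/L_\C(H)$ in (1) and (2).

For all the groups except $\Mod(S_{1,n})$, the matching examples are due to Kin and Shin. They prove that
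$$1/L_\C(\Mod(S_g))\ge1/L_\C(\mathcal H(S_g))\ge g^2-2g-1$$
for $g\ge3$ \cite[Theorem 3]{KS19}. They also prove that $1/L_\C(\Mod(D_n))\ge k^2-4k+2$ for $n\in\{2k-1,2k\}$ and $k\ge4$ \cite[Proposition 5.1]{KS19}. Collapsing the boundary of $D_n$ to a puncture gives the same bound for $\Mod(S_{0,n+1})$.

For $S_{1,n}$ we use the Whitehead link complement. In the basis dual to the meridians, the positive quadrant is a fibered cone, and the class $(p,q)$ in it has norm $p+q$ \cite{Thu86}. The linking number is zero, so for coprime $p$ and $q$ the fiber has $p+q$ punctures. It is therefore $S_{1,p+q}$. By \eqref{eq:plane}, $\rho(p,q)=pq$. Every large $n$ is a sum of coprime positive integers $p,q$ with $|p-q|\le4$. Theorem~\ref{thm:main} now gives $1/L_\C(\Mod(S_{1,n}))\ge n^2/4-O(n)$.
\end{proof}

\end{document}
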